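\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=(\arabic*)}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\calX}{\mathcal X}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\ns}{\mathrm{ns}}
\newcommand{\ol}{\overline}
\newcommand{\hh}{\widehat h}

\title{Chabauty with lattice reduction:\\ rational points on curves in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X/\Q$ be a curve of genus $g\ge2$, given by a plane equation and by $r$ divisors that generate its Mordell--Weil group up to finite index. We give a deterministic algorithm that finds the rational points of logarithmic height at most $T$. Whenever $r/g$ is bounded, its running time is polynomial in $T$ and in the length of the input, with the genus allowed to vary. There is no hypothesis on the N\'eron--Severi group. Together with the height bound recently announced by Alp\"oge, this determines $X(\Q)$ in polynomial time. For $r\le g$, as for the non-split Cartan curves of prime level less than $100$, a variant locates the points of a residue disc in time polynomial in $\log T$.
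\end{abstract}

\tableofcontents

\section{Introduction}

Let $F\in\Z[x,y]$ be absolutely irreducible of degree $d$, and suppose that the smooth projective model $X$ of the curve $F=0$ has genus $g\ge2$. Let $J$ be its Jacobian. In this article we show that one can pass from $J(\Q)$ to $X(\Q)$ in polynomial time, as long as the rank is at most a constant multiple of the genus.

We write $h(P)$ for the logarithmic Weil height of the image of $P\in X(\ol\Q)$ in $\mathbb P^2$. The input consists of $F$ and of degree $0$ divisors $D_1,\dots,D_r$ on $X$. Its length in bits is denoted by $S$ (see Section~\ref{sec:input}).

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given $F$, divisors $D_1,\dots,D_r$ generating a subgroup of finite index of $J(\Q)$, and an integer $T\ge2$, finds all $P\in X(\Q)$ with $h(P)\le T$. If $r\le cg$ with $c\ge1$, it uses at most
\[
(ST)^{O(c^9)}
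\]
bit operations. The implied constant is absolute.
\end{theorem}

To illustrate the statement, take a curve of large genus with $r=10g$ and $\operatorname{End}(J)=\Z$. A search through the values of $x$ takes time exponential in $T$. A search through $J(\Q)$ takes time exponential in $g$, even if the coefficients are known to lie in $\{-1,0,1\}$. The rank is too large for the Chabauty--Coleman method and for quadratic Chabauty. Theorem~\ref{thm:main} applies to such curves with a fixed exponent. We know of no sequence of curves over $\Q$ along which $r/g$ is unbounded.

Our motivation comes from the effective Mordell conjecture. In December 2026, Alp\"oge announced that he and a collaborator have proved it (see \cite[\S1.4]{Tur} for the announcement). We use the form recorded in \cite[\S2.1]{Cub}: if the coefficients of $F$ have logarithmic height at most $\eta$, then every rational solution of $F(x,y)=0$ satisfies
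\begin{equation}\label{eq:mordell}
\max\{h(x),h(y)\}\le(15d)^{2\cdot10^9}(1+\eta)+(15d)^{4\cdot10^{16}}.
\end{equation}
According to \cite{Cub}, Sutherland has checked a Lean proof of this statement. Exhaustive search then computes $X(\Q)$ in exponential time. Theorem~\ref{thm:main}, which does not depend on \eqref{eq:mordell}, has the following consequence.

\begin{cor}\label{cor:main}
Assume \eqref{eq:mordell}. Given $F$ and $r\le cg$ divisors generating a subgroup of finite index of $J(\Q)$, one can determine $X(\Q)$ in deterministic time $S^{O(c^9)}$.
\end{cor}

When $r\le g$, the dependence on the height bound improves exponentially. The terminology of the next statement is fixed in Section~\ref{sec:primes}.

\begin{theorem}\label{thm:log}
Suppose in Theorem~\ref{thm:main} that $r\le g$. Given an admissible prime $p$, an \'etale residue disc and an integer $w\ge1$, one can compute in time $(Spw\log 2T)^{O(1)}$ a list of classes modulo $p^w$ that contains $x(P)$ for every $P\in X(\Q)$ in this disc with $h(P)\le T$.
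\end{theorem}

Let us compare these results with the existing methods. The method of Chabauty and Coleman \cite{Cha,Col} needs $r<g$. Quadratic Chabauty, in its cohomological \cite{BD} or geometric \cite{EL} form, needs $r<g+\rho-1$, where $\rho$ is the N\'eron--Severi rank of $J$. For a general curve $\rho=1$. Both methods only use the $p$-adic closure of the Mordell--Weil group. We use in addition that a rational point has \emph{integer} coordinates of controlled size in this group. Lattice reduction converts this information into exact linear equations, and after enough such equations have been found, Chabauty's argument applies.

The results have three limitations. We take the generators as given, and no general algorithm for finding them is known. We have not implemented the method, and the exponents in \eqref{eq:mordell} make Corollary~\ref{cor:main} a purely theoretical statement. Finally, we do not settle the expected bound $37$ in Serre's uniformity question, to which we return in Section~\ref{sec:example}.

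\subsubsection*{Relation to other recent work}

This article grew out of the equationless quadratic Chabauty method of Hashimoto, Lido, Lombardo, Mascot and Parent \cite{HLLMP} for the curves $X_\ns^+(N)$. Like them, we compute in the Jacobian with the algorithms of Khuri-Makdisi \cite{KM} and Mascot \cite{Mas}. Quadratic Chabauty has now determined $X_\ns^+(N)(\Q)$ for the primes $13\le N\le31$; see \cite{BMV} and the references there. Zehavi \cite{Zeh} has shown that Kim's method \cite{Kim} gives a finite set in sufficiently large depth. We are not aware of a bound for the running time of these methods that is polynomial in the genus.

Lattice reduction has a long history in Diophantine computation, for instance in the work of de Weger \cite{dW} and of Stroeker and Tzanakis \cite{ST}. The Mordell--Weil sieve \cite{BS,BMSST} handles very large height bounds in small genus, but its efficiency is heuristic. The idea of cutting a curve into short arcs and finding an integral equation on each arc by Taylor expansion is due to Bombieri and Pila \cite{BP}. Its algorithmic forms are due to Coppersmith \cite{Cop} and Elkies \cite{Elk}, and Elkies's is the closest to ours. We apply this idea in Mordell--Weil coordinates. The main new point is that each lattice reduction yields a number of equations proportional to the dimension, with no Diophantine hypothesis on the abelian logarithms. This keeps the depth of the recursion bounded.

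\subsubsection*{Structure of this article}

Section~\ref{sec:basic} contains the definitions, and Section~\ref{sec:overview} an outline of the method. In Section~\ref{sec:lattice} we solve a general problem about lattice points and $p$-adic analytic curves. Section~\ref{sec:heights} bounds the Mordell--Weil coordinates of a rational point, and Section~\ref{sec:integrals} deals with abelian integrals. In Section~\ref{sec:summary} we assemble the algorithm and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. In Section~\ref{sec:example} we prove Theorem~\ref{thm:log} and discuss the non-split Cartan curves.

\subsection{Notation}

All implied constants, and the constants $c_0,c_1,c_2$, are absolute and effective. Time is measured in bit operations.
\begin{itemize}[itemsep=1pt]
\item $\Gamma\subset J(\Q)$ the subgroup generated by the classes of the $D_i$
\item $H$ the pullback to $X$ of the line at infinity, and $\iota\colon X\to J$ the map $P\mapsto[dP-H]$
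\item $\hh$ the N\'eron--Tate height on $J$ attached to twice the theta divisor
\item $h_F(J)$ the stable Faltings height
\item $\|\varphi\|$ the Gauss norm of a power series $\varphi$ over $\Q_p$ converging on the closed unit disc
\item $|a|$ and $|a|_\infty$ the Euclidean and maximum norms of an integer vector $a$
\end{itemize}
A vector in $\Z_p^n$ is \emph{primitive} if it is nonzero modulo $p$.

\section{Basic definitions}\label{sec:basic}

\subsection{The input}\label{sec:input}

Polynomials are written densely, with coefficients in binary. A divisor is a list of closed points with signs, repetitions being allowed. Each closed point is a nonsingular point of the affine curve $F=0$, given by its coordinates in a number field $\Q[z]/(\psi)$. Every divisor on $X$ is linearly equivalent to one of this form. We have $d,g,r\le S$. By adding zero divisors, we may and do assume that $r\ge g$.

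All but $O(d^2)$ lines through a nonsingular point meet the plane curve in $d$ distinct points. We can therefore replace $x$ by $x+ay$, for an integer $0\le a\le S^{O(1)}$, and rescale $y$, so that the following hold.
\begin{itemize}[itemsep=1pt]
\item $F$ is monic of degree $d$ in $y$. Thus $x\colon X\to\mathbb P^1$ has degree $d$, and $H=x^*(\infty)$.
\item If $\Delta\in\Z[x]$ is the discriminant of $F$ with respect to $y$, then the $D_i$ are supported on the affine curve $Y$ defined by $F=0$, $\Delta(x)\ne0$.
\end{itemize}
This replaces $S$ by $S^{O(1)}$ and $T$ by $T+S^{O(1)}$, which does not affect our statements.

\subsection{Standard algorithms}\label{sec:standard}

Linear algebra over $\Z$ and $\Q$, factorization of polynomials over number fields \cite{LLL,Len}, and Puiseux expansions \cite{Chi,Wal} take deterministic polynomial time. In particular, the rational points of $X\setminus Y$ can be listed in time $S^{O(1)}$. Riemann--Roch spaces over $\Q$ are cut out by linear conditions on Puiseux expansions, so they too are computable in polynomial time. We compute in this way a basis
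\[
\omega_i=A_i(x,y)\,\frac{dx}{F_y},\qquad A_i\in\Z[x,y],\quad\deg A_i\le d-3\qquad(1\le i\le g)
\]
of the regular differentials on $X$, where $F_y=\partial F/\partial y$.

Given a sublattice $L\subset\Z^n$ of finite index, the LLL algorithm \cite{LLL} finds in polynomial time a basis $a_1,\dots,a_n$ of $L$ with
\begin{equation}\label{eq:LLL}
|a_1|\cdots|a_n|\le2^{n^2/4}\,[\Z^n:L].
\end{equation}

\subsection{Admissible primes and residue discs}\label{sec:primes}

Let $\Delta_0\in\Z[x]$ be the primitive squarefree part of $\Delta$. A prime $p$ is \emph{admissible} if $p>d^2$ and $p$ divides neither the leading coefficient of $\Delta$ nor the discriminant of $\Delta_0$. All but $S^{O(1)}$ primes are admissible.

For such a prime, let $\calX$ be the normalization of $\mathbb P^1_{\Z_p}$ in $\Q_p(X)$. It is a cover of degree $d<p$, \'etale outside the divisor $\{\Delta_0=0\}\cup\{\infty\}$, and this divisor is \'etale over $\Z_p$. By Abhyankar's lemma, $\calX$ is smooth over $\Z_p$ (see \cite[\S3]{Ful}).

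An \emph{\'etale residue disc} is the set of points of $Y(\Z_p)$ that reduce to a given point of $Y(\F_p)$. There are at most $pd$ such discs. By Hensel's lemma, each consists of the points
\[
P_t=\bigl(x_0+pt,\ y(pt)\bigr),\qquad t\in\Z_p,
\]
where $x_0\in\{0,\dots,p-1\}$ and $y(s)\in\Z_p[[s]]$ satisfies $F(x_0+s,y(s))=0$.

\subsection{The abelian logarithm}

Let $M=\#J(\F_p)$. This number is computable in deterministic time $(Sp)^{O(1)}$, see \cite{Kyn}. We use the homomorphism
\[
\lambda\colon J(\Q_p)\longrightarrow\Z_p^g,\qquad\gamma\longmapsto\Bigl(\int_0^{M\gamma}\omega_i\Bigr)_{1\le i\le g}.
\]
Its values are integral because the $\omega_i$ extend to $\calX$ and $M\gamma$ reduces to $0$. It vanishes on torsion points. On an \'etale residue disc, the coordinates of $\lambda(\iota(P_t))$ are the power series
\begin{equation}\label{eq:z}
z_i(t)=z_i(0)+dM\int_0^{pt}\frac{A_i}{F_y}\bigl(x_0+s,y(s)\bigr)\,ds .
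\end{equation}
For $n\ge1$, the coefficient of $t^n$ lies in $(p^n/n)\Z_p$, so it has valuation at least $n/2$.

\section{Overview of the method}\label{sec:overview}

Let $P_t$ be a rational point in an \'etale residue disc. There are integers $n_0\ne0,n_1,\dots,n_r$ such that $n_0\iota(P_t)=\sum n_i[D_i]$ modulo torsion. Applying $\lambda$ gives
\begin{equation}\label{eq:linear}
n_0\,\bigl(1,z_1(t),\dots,z_g(t)\bigr)=\Bigl(n_0,\ \sum_{i=1}^rn_i\lambda(D_i)\Bigr).
\end{equation}
Fix $\nu\ge1$ and put
\[
G=\binom{g+\nu}{\nu},\qquad R=\binom{r+\nu}{\nu}.
\]
Let $f(t)$ be the column vector of the $G$ monomials of degree at most $\nu$ in the $z_i(t)$. Let $v\in\Z^R$ be the vector of the monomials of degree $\nu$ in $n_0,\dots,n_r$. Taking monomials of degree $\nu$ on both sides of \eqref{eq:linear}, we obtain
\begin{equation}\label{eq:basic}
\Lambda v=u\,f(t),\qquad u=n_0^\nu,
\end{equation}
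where the matrix $\Lambda\in\Z_p^{G\times R}$ depends only on the $\lambda(D_i)$.

Suppose we know that $v$ lies in a subspace $V\subset\Q^R$. If $\Lambda(V)$ does not span $\Q_p^G$, or nearly fails to, then \eqref{eq:basic} gives an equation for $t$, as in Chabauty's method. Otherwise we cut the disc into subdiscs. On each of them, $f$ stays very close to the span of its first $\lfloor G/2\rfloor$ Taylor coefficients. This imposes at least $G/2$ congruences on $v$ to a large modulus. Lattice reduction turns them into at least $G/4$ exact equations, which define a smaller subspace. After at most $4R/G$ rounds we are in the first situation.

If $|v|_\infty\le B$ and $R/G$ is bounded, the number of subdiscs grows like $B^{O(1/G)}$. We shall prove that $\log B=O(\nu rg^2\log ST)$. Since $G\ge g^3/6$ for $\nu=3$, cubic monomials suffice to make $B^{1/G}$ polynomial in $ST$.

\section{Lattice points and \texorpdfstring{$p$}{p}-adic analytic curves}\label{sec:lattice}

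This section is independent of the curve $X$. We fix a prime $p$, integers $R\ge G\ge2$, $B\ge3$ and $Z,w\ge1$, a matrix $\Lambda\in\Z_p^{G\times R}$ and a column vector $f\in\Z_p[[t]]^G$. We assume that
\begin{itemize}[itemsep=1pt]
\item[(A)] for every $n$, the coefficients of $t^n$ in $f$ have valuation at least $n/2$;
\item[(B)] $\|bf\|\ge p^{-Z}$ for every primitive row vector $b\in\Z_p^G$.
\end{itemize}
A \emph{solution} is a pair $(t,v)\in\Z_p\times\Z^R$ such that $|v|_\infty\le B$ and $\Lambda v=uf(t)$ for some integer $u$ with $0<|u|\le B$. We put $C=R/G$.

\begin{theorem}\label{thm:lattice}
From the first $(RZw\log B)^{O(1)}$ $p$-adic digits of $\Lambda$ and $f$, one can compute in deterministic time
\[
(pRZw\log B)^{O(C)}\;2^{O(C^3)}\;B^{O(C^2/G)}
\]
a list of classes modulo $p^w$ that contains $t$ for every solution $(t,v)$.
\end{theorem}

\subsection{Choice of precision}

Let $\ell=\lfloor G/2\rfloor$, and let $m$ be the least positive integer such that
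\begin{equation}\label{eq:m}
p^{m\ell G}>(2^RB)^{4R}.
\end{equation}
Since $\ell\ge G/3$, we have
\begin{equation}\label{eq:pm}
p^m\le p\,(2^RB)^{12R/G^2}=p\,2^{12C^2}B^{12C/G}.
\end{equation}
Put $k=m\ell$ and $K=k+Z+2Zw+1$. Both are at most $(RZw\log B)^{O(1)}$.

There are $O(\log B)$ possibilities for the valuation $e$ of $u$, and we treat them one at a time. Fix $e$. Replace $\Lambda$ by a rational matrix congruent to $p^{-e}\Lambda$ modulo $p^K$. Replace $f$ by a vector of integer polynomials of degree less than $2K$ that is congruent to it modulo $p^K$. This is possible by (A), and it preserves (A) and (B) because $K>Z$. The solutions under consideration now satisfy
\begin{equation}\label{eq:approx}
\Lambda v\equiv u\,f(t)\pmod{p^K}\qquad\text{for some }u\in\Z_p^\times.
\end{equation}
From here on, all computations are exact computations with rational numbers.

\begin{lemma}\label{lem:zeros}
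If $b\in\Z_p^G$ is primitive, then $bf$ has at most $2Z$ zeros $\alpha$ in the closed unit disc of $\ol\Q_p$, counted with multiplicity. For $t\in\Z_p$ we have $|bf(t)|_p\ge p^{-Z}\prod_\alpha|t-\alpha|_p$.
\end{lemma}

\begin{proof}
The number of these zeros is the largest index at which the Gauss norm of $bf$ is attained. By (A) and (B), it is at most $2Z$. Factoring $bf$ gives $|bf(t)|_p=\|bf\|\prod_\alpha|t-\alpha|_p$.
\end{proof}

We say that a class $a+p^n\Z_p$ \emph{meets a zero} of a polynomial $\varphi$ if $\varphi$ has a zero $\alpha\in\ol\Q_p$ with $|\alpha-a|_p\le p^{-n}$. This can be read off the Newton polygon of $\varphi(a+p^nt)$. If the class does not meet a zero, then $|\varphi|_p$ is constant on it, equal to $\|\varphi(a+p^nt)\|$. For fixed $n$, each zero is met by at most one class.

\subsection{One round of reduction}

Call a subspace $V\subset\Q^R$ \emph{small} if it is given by at most $R$ linear equations whose coefficients are integers of absolute value at most $p^k$. Put $N_0=p^m(1+2pGZK)$.

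\begin{prop}\label{prop:round}
Given a small subspace $V$, one can compute in time $N_0(pRK)^{O(1)}$ one of the following:
\begin{enumerate}[itemsep=1pt]
\item at most $2Z$ classes modulo $p^w$ that contain $t$ for every solution $(t,v)$ with $v\in V$;
\item at most $N_0$ small subspaces of $V$, each of codimension at least $G/4$ in $V$, whose union contains $v$ for every solution $(t,v)$ with $v\in V$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R'=\dim V$. Choose $R'$ of the $R$ coordinates so that the projection $V\to\Q^{R'}$, $v\mapsto v'$, is an isomorphism. Write $\Lambda v=\Lambda'v'$ for $v\in V$. For a solution we have $v'\in\Z^{R'}$ and $|v'|_\infty\le B$.

The Smith form of $\Lambda'$ over $\Z_{(p)}$ provides a basis $b_1,\dots,b_G$ of $\Z_{(p)}^G$ and exponents $e_i\in\Z\cup\{\infty\}$ such that
\[
b_i\Lambda'=p^{e_i}\mu_i,\qquad\mu_i\in\Z_{(p)}^{R'}.
\]
Here $p^\infty=0$, and the rows $\mu_i$ with $e_i<\infty$ are linearly independent modulo $p$.

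Suppose first that $e_i\ge K-k$ for some $i$. Then \eqref{eq:approx} gives $|b_if(t)|_p\le p^{k-K}<p^{-Z-2Zw}$. By Lemma~\ref{lem:zeros}, the class of $t$ modulo $p^w$ meets a zero of $b_if$. For each $n\le w$, at most $2Z$ classes modulo $p^n$ do so, and we find them one digit at a time. This is outcome (1).

Suppose now that $e_i<K-k$ for all $i$, so that in particular $R'\ge G$. Put $\varphi_i=p^{-e_i}b_if$. Let $\varphi$ be the column vector of the $\varphi_i$, and let $\mu$ be the matrix with rows $\mu_i$. Then \eqref{eq:approx} gives
\begin{equation}\label{eq:mu}
\mu v'\equiv u\,\varphi(t)\pmod{p^k}.
\end{equation}
In particular $\varphi(t)\in\Z_p^G$, although the coefficients of $\varphi$ need not be integral.

\emph{Step 1: making $\varphi$ integral.} Starting from $\Z_p$, we treat a class $a+p^n\Z_p$ as follows. If $\varphi(a+p^nt)$ has integral coefficients, we accept the class. Otherwise we choose $i$ with $\|\varphi_i(a+p^nt)\|>1$. If the class does not meet a zero of $\varphi_i$, then $|\varphi_i|_p>1$ on it, and we discard it. In the remaining case we split it into $p$ classes modulo $p^{n+1}$.

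By Lemma~\ref{lem:zeros}, at most $2GZ$ classes are split for each $n$. None is split for $n=K$: since $\|\varphi_i\|\le p^K$, the nonconstant coefficients of $\varphi_i(a+p^Kt)$ are integral, so a Gauss norm greater than $1$ is attained by the constant term alone. Hence at most $1+2pGZK$ classes are accepted, and they contain $t$ for every solution with $v\in V$.

\emph{Step 2: congruences.} Cut each accepted class into $p^m$ equal subclasses. This gives at most $N_0$ classes $U=a+p^n\Z_p$, on each of which
\[
\varphi(a+p^nt)=\sum_{j\ge0}p^{mj}\xi_jt^j,\qquad\xi_j\in\Z_{(p)}^G.
\]
Fix $U$. Choose $G-\ell$ row vectors $\beta\in\Z_{(p)}^G$, independent modulo $p$, that annihilate $\xi_0,\dots,\xi_{\ell-1}$. Since $k=m\ell$, each $\beta\varphi$ vanishes modulo $p^k$ on $U$.

Let $L\subset\Z^{R'}$ be the lattice of vectors that are congruent modulo $p^k$ to a $\Z_{(p)}$-linear combination of the rows $\beta\mu$. These rows are independent modulo $p$, so
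\begin{equation}\label{eq:index}
[\Z^{R'}:L]=p^{k(R'-G+\ell)}\le p^{k(R'-G/2)}.
\end{equation}
By \eqref{eq:mu}, if $(t,v)$ is a solution with $t\in U$ and $v\in V$, then the scalar product of $v'$ with any vector of $L$ is divisible by $p^k$.

\emph{Step 3: equations.} Compute a basis $a_1,\dots,a_{R'}$ of $L$ satisfying \eqref{eq:LLL}. Call $a_i$ \emph{short} if $RB|a_i|<p^k$. If $a_i$ is short, the integer $a_i\cdot v'$ is divisible by $p^k$ and has absolute value less than $p^k$, so it is zero.

We claim that at least $G/4$ of the $a_i$ are short. Suppose that only $s<G/4$ are. The short ones have norm at least $1$, because they are nonzero integer vectors. Together with \eqref{eq:LLL} and \eqref{eq:index}, this gives
\[
p^{k(R'-G/4)}(RB)^{-R}\le\Bigl(\frac{p^k}{RB}\Bigr)^{R'-s}\le\prod_i|a_i|\le2^{R^2/4}p^{k(R'-G/2)}.
\]
Hence $p^{kG/4}\le(2^{R/4}RB)^R\le(2^RB)^R$, which contradicts \eqref{eq:m}.

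The equations $a_i\cdot v'=0$ with $a_i$ short are independent on $V$. They define a small subspace of codimension at least $G/4$ in $V$. Letting $U$ vary, we obtain outcome (2).

As for the running time, the inverse of the projection $V\to\Q^{R'}$ is given by quotients of minors of the equations of $V$. Thus $\Lambda'$ has bit length $(pRK)^{O(1)}$, and each of the operations above is a polynomial-time computation on data of such length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
For each $e$, apply Proposition~\ref{prop:round} to $V=\Q^R$, and then recursively to every subspace that it returns. The dimension drops by at least $G/4$ in each round, so the recursion has depth at most $4C$. The proposition is therefore used $O(N_0^{4C})$ times. Every solution is accounted for by one of the lists in outcome (1). The bound on the running time follows from \eqref{eq:pm}.
\end{proof}

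\section{Heights and Mordell--Weil coordinates}\label{sec:heights}

We return to the curve $X$ and bound the integers $n_i$ in \eqref{eq:linear}. Since the dependence on the genus matters, we include proofs of the two upper bounds that we need.

\subsection{Two upper bounds}

\begin{lemma}\label{lem:NT}
For $Q\in Y(\ol\Q)$ we have $\hh(\iota(Q))\le S^{O(1)}\bigl(1+h(x(Q))\bigr)$.
\end{lemma}

\begin{proof}
Let $Q=Q_1,\dots,Q_d$ be the points above $x(Q)$. We work over a number field over which they are all defined, and sums over its places $v$ carry the weights used in the absolute Weil height. For each $i$, write
\[
F\bigl(x(Q)+s,\ y(Q_i)+u\bigr)=\sum_{a,b}c_{ab}s^au^b,\qquad\kappa_{i,v}=\max_{a,b}|c_{ab}/c_{01}|_v .
\]
Here $c_{00}=0$ and $c_{01}\ne0$. The sum $\sum_v\log\kappa_{i,v}$ is the projective height of $(c_{ab})$, so it is at most $S^{O(1)}(1+h(x(Q)))$.

Put $\rho_{i,v}=\kappa_{i,v}^{-2}$ for finite $v$, and $\rho_{i,v}=(4\kappa_{i,v})^{-2}$ for infinite $v$. The implicit function $u(s)$ converges for $|s|_v<\rho_{i,v}$. At a finite place this follows by rescaling $s$ and $u$ so that the equation becomes integral with unit derivative in $u$. At an infinite place, Cauchy's majorant gives convergence for $|s|<(1+2\kappa_{i,v})^{-2}$.

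We obtain an open disc $U_{i,v}$ around $Q_i$ in the complex or Berkovich curve $X_v^{\mathrm{an}}$, which $s=x-x(Q)$ maps isomorphically onto $\{|s|_v<\rho_{i,v}\}$. For fixed $v$ these discs are pairwise disjoint. Indeed, $x$ is \'etale along any section, so two sections over a disc that meet must coincide.

Give $Q_i$ the Green function that equals $\log(\rho_{i,v}/|s|_v)$ on $U_{i,v}$ and $0$ elsewhere. For almost all $v$, this is the Green function coming from the smooth model. We obtain an integrable adelic divisor $\ol Q_i$. Its curvature at $v$ is supported on the boundary of $U_{i,v}$, where all $d$ Green functions vanish. Therefore
\[
\ol Q_i\cdot\ol Q_j=0\quad(i\ne j),\qquad\ol Q_i^{\,2}=\sum_v\log\rho_{i,v}.
\]
By the Hodge index theorem \cite{Fal,Hri,YZ}, a divisor $D$ of degree $0$ satisfies $\hh([D])\le-\ol D^{\,2}$ for \emph{every} integrable extension $\ol D$. Apply this to $\ol D=d\,\ol Q_1-\sum_i\ol Q_i$.
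\end{proof}

\begin{lemma}\label{lem:faltings}
We have $h_F(J)\le S^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the lattice of regular differentials $A\,dx/F_y$ on $X$ with $A\in\Z[x,y]$ of degree at most $d-3$. Choose a number field, with ring of integers $\calO$, over which $X$ has semistable reduction. Let $\calX'$ be a regular model over $\calO$ that dominates both the minimal regular model and the projective plane model $\mathcal C$ defined by $F$. The trace map embeds the Hodge bundle $H^0(\calX',\omega_{\calX'/\calO})$ in
\[
H^0(\mathcal C,\omega_{\mathcal C/\calO})=\calO[x,y]_{\le d-3}\,\frac{dx}{F_y},
\]
and hence in $\Omega\otimes\calO$. It follows that $h_F(J)\le-\log\operatorname{covol}(\Omega)+O(g)$, where the covolume is taken for the $L^2$ norm.

For the Euclidean norm $|A|$ on coefficients, the covolume of $\Omega$ is at least $1$. So it suffices to show that $|A|\le\exp(S^{O(1)})\,\|A\,dx/F_y\|_{L^2}$ on $\Omega\otimes\C$. Choose $d$ integers $a\in[0,d^2]$ with $\Delta(a)\ne0$. The complex discs constructed in the proof of Lemma~\ref{lem:NT} around the $d^2$ points above them have radius at least $\exp(-S^{O(1)})$. The mean value inequality on these discs bounds the values of $A$ at their centres. Lagrange interpolation, first in $y$ and then in $x$, bounds the coefficients of $A$. Each step loses a factor of at most $\exp(S^{O(1)})$.
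\end{proof}

\subsection{The size of the coordinates}

We use the following weak form of the lower bounds of Bosser--Gaudron \cite{BG} and Gaudron--R\'emond \cite{GR}: there is an absolute constant $c_0$ such that every point $\gamma\in J(\Q)$ of infinite order satisfies
\begin{equation}\label{eq:lower}
\hh(\gamma)\ge\bigl(g+\max\{1,h_F(J)\}\bigr)^{-c_0g^2}.
\end{equation}

\begin{prop}\label{prop:coords}
Put $B_0=(S^{g^2}T)^{c_1r}$, with $c_1$ a large enough integer. For every $P\in Y(\Q)$ with $h(P)\le T$, there are integers $n_0\ne0,n_1,\dots,n_r$ of absolute value at most $B_0$ such that $n_0\iota(P)-\sum n_i[D_i]$ is torsion.
\end{prop}

\begin{proof}
If $D_i=\sum\pm Q$ over $\ol\Q$, then $d[D_i]=\sum\pm\iota(Q)$. By Lemma~\ref{lem:NT}, the points $\iota(P)$ and $[D_i]$ have N\'eron--Tate height at most $h_+=S^{O(1)}T$. By \eqref{eq:lower} and Lemma~\ref{lem:faltings}, the nonzero vectors of the lattice $J(\Q)/\text{torsion}$ have height at least $h_-=S^{-O(g^2)}$.

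Let $r'\le r$ be the rank of this lattice. If $r'=0$ there is nothing to prove. Otherwise, by Minkowski's theorem, its covolume is at least $(h_-/r')^{r'/2}$. Choose $r'$ independent classes among the $[D_i]$, and write them and $\iota(P)$ in a basis of the lattice. The signed maximal minors of the resulting $r'\times(r'+1)$ integer matrix give a relation with $n_0\ne0$. By Hadamard's inequality, they are at most $(r'h_+/h_-)^{r'/2}\le B_0$ in absolute value.
\end{proof}

The algorithm only needs the number $B_0$. It does not compute canonical heights, and it does not saturate $\Gamma$.

\section{Computations with abelian integrals}\label{sec:integrals}

We fix an admissible prime $p$ and an \'etale residue disc.

\subsection{Computing the logarithm}

The next lemma could also be approached through Coleman integration, as in \cite{BT}. We use arithmetic in the Jacobian.

\begin{lemma}\label{lem:logs}
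The vectors $\lambda(D_i)$ and the series $z_i(t)$ can be computed modulo $p^n$ in time $(Spn)^{O(1)}$.
\end{lemma}

\begin{proof}
By \eqref{eq:z}, it is enough to compute $\lambda(\gamma)$ for $\gamma=[D_i]$ and for $\gamma=\iota(P_0)$. Since $p>d^2$, there are integers $a_1,\dots,a_d\in[0,p)$ that are distinct and satisfy $p\nmid\Delta(a_i)$. Put $\calL=\calO_\calX(dH)$, which has degree $d^2\ge2g+1$. The section $\sigma_0=\prod(x-a_i)$ of $\calL$ has a divisor $E_0\subset Y$ that is \'etale over $\Z_p$.

A function $\sigma\in H^0(X_{\Q_p},jH)$ extends to $\calX$ exactly when $\Delta\sigma$, written as a polynomial of degree less than $d$ in $y$, has integral coefficients. So we obtain $H^0(\calX,jH)$ by saturating at $p$ a Riemann--Roch space computed over $\Q$.

As in \cite{KM,Mas} and \cite[\S4.1]{HLLMP}, a class $[E-E_0]$, with $E$ a relative effective divisor of degree $d^2$, is encoded by $W_E=H^0(\calL^2(-E))\subset H^0(\calL^2)$. For $[D_i]$ we take the saturation of $\sigma\cdot H^0(X,\calL(-D_i))$, where $0\ne\sigma\in H^0(X,\calL(D_i))$. For $\iota(P_0)$ we take $H^0((d+1)H-dP_0)$, which we find by expanding at $P_0$.

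The group law consists of a bounded number of products and quotients of such modules. All the modules involved are direct summands whose formation commutes with base change. The group law can therefore be carried out modulo $p^n$ by deterministic linear algebra, with no loss of precision. With $O(\log M)$ additions we compute $W_E$ such that $[E-E_0]=M\gamma$.

Modulo $p$, the divisor $E$ is equivalent to $E_0$, so it is the divisor of a section $\ol\sigma$ of $\calL_{\F_p}$. We find $\ol\sigma$ from the linear condition $\ol\sigma\cdot H^0(\calL_{\F_p})\subset W_E\otimes\F_p$. Lift $\ol\sigma\,\ol\sigma_0$ to an element $\sigma\in W_E$ and write $\operatorname{div}\sigma=E+E'$. Then $E'\equiv E_0\pmod p$ and $[E_0-E']=M\gamma$. Moreover,
\[
W_{E'}=\{\sigma'\in H^0(\calL^2):\sigma'W_E\subset\sigma H^0(\calL^2)\}.
\]
From this we obtain the \'etale algebra $\mathcal A=\calO(E')=H^0(\calL^2)/W_{E'}$ and the tautological point $(x',y')\in Y(\mathcal A)$.

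Let $a\in\mathcal A$ be the root of $\prod(x-a_i)$ that is congruent to $x'$ modulo $p$. Let $y'(s)\in\mathcal A[[s]]$ be the solution of $F(x'+s,y'(s))=0$ with $y'(0)=y'$. The $i$th coordinate of $\lambda(\gamma)$ is
\[
\operatorname{Tr}_{\mathcal A/\Z_p}\int_0^{a-x'}\frac{A_i}{F_y}\bigl(x'+s,y'(s)\bigr)\,ds .
\]
As $a-x'\in p\mathcal A$, the first $2n$ terms of the series give this value modulo $p^n$.
\end{proof}

\subsection{A zero estimate}

\begin{lemma}\label{lem:wronskian}
The vector $f$ of Section~\ref{sec:overview} satisfies conditions {\rm(A)} and {\rm(B)} with $Z=(SG)^{O(1)}$.
\end{lemma}

\begin{proof}
Condition (A) holds for the $z_i$ and is stable under products.

For (B), consider the ring $\mathcal R=\Z[x,y,1/F_y]/(F)$ with the derivation $\partial=d/dx$. Extend $\partial$ to the polynomial ring $\mathcal R[I_1,\dots,I_g]$ by $\partial I_i=A_i/F_y$. Let $\mathcal W$ be the Wronskian of the $G$ monomials of degree at most $\nu$ in the $I_i$. Translations of the $I_i$ by constants commute with $\partial$ and act unipotently on the span of these monomials. They therefore fix $\mathcal W$, so $\mathcal W\in\mathcal R$.

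We claim that $\mathcal W\ne0$. Specialize $I_i$ to a local complex primitive of $\omega_i$. A polynomial relation between these primitives persists under analytic continuation. The polynomial then vanishes on a translate of the period lattice, which is Zariski dense in $\C^g$, so it is zero. The monomials are thus linearly independent holomorphic functions, which proves the claim.

Setting $I_i=0$ in the determinant, we find $\mathcal W=A/F_y^j$ for some $j\ge0$, where $A\in\Z[x,y]$ has degree and logarithmic height at most $(SG)^{O(1)}$. The norm of $A$ is a nonzero polynomial $\mathcal N\in\Z[x]$ that satisfies bounds of the same form, and $A$ divides $\mathcal N$ in $\Z[x,y]/(F)$. Since $F_y$ is a unit on the disc,
\[
\|\mathcal W(P_t)\|=\|A(P_t)\|\ge\|\mathcal N(x_0+pt)\|\ge p^{-(SG)^{O(1)}} .
\]
The last inequality comes from the leading coefficient. By \eqref{eq:z}, the Wronskian of $f$ with respect to $t$ is $p^{G(G-1)/2}(dM)^{j'}\mathcal W(P_t)$ for some $j'\le\nu G$. The valuation of $dM$ is at most $2g$, so this Wronskian also has Gauss norm at least $p^{-(SG)^{O(1)}}$.

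Finally, a primitive $b$ is the first row of a matrix in $\mathrm{GL}_G(\Z_p)$. Multiply the Wronskian matrix of $f$ by this matrix. All entries of the product have Gauss norm at most $1$, and those in the first row have Gauss norm at most $\|bf\|$. Hence $\|bf\|$ is at least the Gauss norm of the Wronskian.
\end{proof}

\section{Summary of the algorithm}\label{sec:summary}

We first record the cost of one residue disc. Let $\nu,G,R$ be as in Section~\ref{sec:overview}, let $C=R/G$, and let $B_0$ be as in Proposition~\ref{prop:coords}.

\begin{prop}\label{prop:disc}
Given an admissible prime $p$, an \'etale residue disc and $w\ge1$, one can compute in time
\[
(SpRw\log B_0)^{O(C)}\;2^{O(C^3)}\;B_0^{O(\nu C^2/G)}
\]
a list of classes modulo $p^w$ that contains $x(P)$ for every rational point $P$ of the disc with $h(P)\le T$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:coords} and \eqref{eq:basic}, such a point $P=P_t$ gives a solution $(t,v)$ in the sense of Section~\ref{sec:lattice}, with $B=B_0^\nu$. Lemma~\ref{lem:wronskian} verifies the hypotheses of Theorem~\ref{thm:lattice}, and Lemma~\ref{lem:logs} supplies its input. We conclude since $x(P_t)=x_0+pt$.
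\end{proof}

The algorithm of Theorem~\ref{thm:main} is the following, where $c_2$ is a large enough constant.
\begin{enumerate}
\item Normalize the input as in Section~\ref{sec:input}. Compute the $\omega_i$ and the rational points of $X\setminus Y$.
\item For every admissible prime $p\le(ST)^{c_2}$ and every \'etale residue disc, do the following.
\begin{enumerate}[label=(\alph*)]
\item Apply Proposition~\ref{prop:disc} with $\nu=3$ and $w=2T+1$.
\item For each class in the list, use the Euclidean algorithm to look for a fraction $a/b$ in it with $|a|,|b|\le e^T$ and $p\nmid b$. There is at most one, because $p^w>2e^{2T}$.
\item For each fraction found, compute the rational roots of $F(a/b,y)$.
\end{enumerate}
\item Return those of the points found that satisfy the given height bound.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P\in Y(\Q)$ satisfy $h(P)\le T$, and write $x(P)=a/b$ in lowest terms. The nonzero integer $b^{1+\deg\Delta}\Delta(a/b)$ has at most $(ST)^{O(1)}$ prime factors. So some admissible prime $p\le(ST)^{c_2}$ does not divide it. For this prime, $P$ lies in an \'etale residue disc, and step (2) finds it.

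Since $g\le r\le cg$, we have $C\le c^3$. Since $G\ge g^3/6$, we also have
\[
\frac{\log B_0}{G}=O\Bigl(\frac{r\,(g^2\log S+\log T)}{g^3}\Bigr)=O(c\log ST).
\]
By Proposition~\ref{prop:disc}, each disc takes time $2^{O(c^9)}(ST)^{O(c^7)}$. There are $(ST)^{O(1)}$ discs in all, and each class is processed in time $(ST)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By \eqref{eq:mordell}, the affine rational points have height at most $S^{O(1)}$. The same is clear for the points at infinity. Apply Theorem~\ref{thm:main} with $T$ equal to this bound.
\end{proof}

\section{The case \texorpdfstring{$r=g$}{r=g} and the example of non-split Cartan curves}\label{sec:example}

When $r=g$ we have $C=1$ for every $\nu$, so we are free to take $\nu$ large.

\begin{proof}[Proof of Theorem~\ref{thm:log}]
After adding zero divisors, we have $r=g$. Write $G_\nu=\binom{g+\nu}{\nu}$, and let $\nu\ge1$ be the least integer with $G_\nu\ge\nu\log_2B_0$. Since $g\ge2$, we have $G_\nu\ge\nu^2/2$, and so $\nu=O(\log B_0)$. The minimality of $\nu$ and the inequality $G_\nu\le(g+1)G_{\nu-1}$ give $G_\nu=O(g\log^2B_0)$. Now $B_0^{\nu/G_\nu}\le2$ and $\log B_0=O(g^3\log S+g\log T)$. The theorem follows from Proposition~\ref{prop:disc}.
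\end{proof}

Let $X=X_\ns^+(N)$, with $N\ge13$ prime. The rank equals the genus at least for $N<100$, and the method of \cite{HLLMP} begins by finding a subgroup $\Gamma$ of finite index spanned by Heegner divisors. Given this subgroup and a plane model, Theorems~\ref{thm:main} and~\ref{thm:log} apply.

Several ingredients of \cite{HLLMP} are then unnecessary: the regular model at $N$, the trace zero Hecke correspondences, and the integral points of the Mumford torsor. So are the hypotheses on the image of $\Gamma$ in $J(\F_p)$ and $J(\Z/p^2\Z)$. A degenerate logarithm only makes outcome (1) of Proposition~\ref{prop:round} occur earlier. In exchange, our method needs a height bound, whereas a successful quadratic Chabauty computation does not.

Alp\"oge's announcement also includes the statement that $X_\ns^+(N)(\Q)$ consists of CM points for $N>2^{2^{161}}$, see \cite[\S1.4]{Tur}. Serre's conjectural bound $37$ concerns the levels that remain. For such a level, once $\Gamma$ is known, Theorem~\ref{thm:main} decides whether there is a non-CM point up to any prescribed height, in polynomial time if $r/g$ is bounded. Treating all the remaining levels will require an argument that is uniform in $N$.

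\end{document}
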